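\documentclass[a4paper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\ve{\varepsilon}\def\la{\lambda}\def\La{\Lambda}\def\vf{\varphi}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bE{\mathbb E}\def\bP{\mathbb P}
\def\cL{\mathcal L}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cH{\mathcal H}\def\cJ{\mathcal J}

\begin{document}

\title{Euler limit and Green--Kubo formula for driven lattice gases with unknown stationary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study one-dimensional exclusion processes whose jump rates are a Bernoulli-reversible, possibly non-gradient, part plus $\ve$ times an arbitrary local perturbation.
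In general such a process is not attractive, and its stationary measures are unknown.
We prove that on the time scale $N/\ve$ the density converges to the entropy solution of a scalar balance law, past shocks and without any convexity of the flux.
The size $N$ may be sent to infinity first and $\ve$ to zero afterwards.
Boundary reservoirs and sources that blow up at the boundary are allowed.
As consequences, the stationary current of the infinite system obeys the Green--Kubo formula to first order in the field, and that of the open system obeys the extremal current principle to the same order.
\end{abstract}

\section{Introduction}

This paper derives the entropy solution of the balance law
\begin{equation}\label{eq:bl}
  \partial_tu+\partial_x[J(u)]+V(x)(u-\varrho(x))=0,\qquad u(0,\cdot)=u_0,
\end{equation}
from a general class of driven lattice gases.
The space is the line, the circle, or the interval $(0,1)$ with boundary data $\alpha$, $\beta$.
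On the interval the boundary data are understood as in \cite{BLN,Otto} when $V$ is integrable, and as in the work of Xu \cite{Xu23} when it is not.
That work was motivated by a formal hydrodynamic limit, and it raises the question of which particle systems are governed by \eqref{eq:bl}.

The known derivations of entropy solutions rest on one of two structures.
The first is monotonicity.
Attractive systems are treated in \cite{Rez91,BGRS}, with open boundaries in \cite{Bah}, and monotone growth models in \cite{Rez02}.
The second is an explicit family of invariant measures.
It gives the limit up to the first shock by relative entropy \cite{Yau}.
It gives the limit past shocks by compensated compactness \cite{Fritz04,FT}, provided that a stirring of intensity $\sigma_N\gg\sqrt N$ is added to the dynamics.
The latter method is carried to open systems in \cite{Xu21}, and to \eqref{eq:bl} in \cite{XZ}, in both cases for the simple exclusion process.
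See \cite{Seth} for a recent account.

A generic driven lattice gas has neither structure.
For the non-gradient gas in a field of strength $\ve$, the hydrodynamic limit is known when $\ve$ is of order $1/N$ \cite{BFG}.
In that regime the limit equation is parabolic and has no shocks.

We use neither structure, and we let $\ve\to0$ arbitrarily slowly, in particular after $N\to\infty$.
The results are the following.
\begin{itemize}
\item The density converges to the entropy solution of \eqref{eq:bl}, for integrable and for non-integrable $V$.
In terms of added stirring, $\sigma_N\gg\sqrt N$ is replaced by $\sigma_N\to\infty$, and the driving rates become arbitrary.
\item In a field $E$, every ergodic stationary state of density $\rho$ carries the current $E\sigma(\rho)+o(E)$, where $\sigma$ is the Green--Kubo conductivity.
\item Between two reservoirs, the stationary current is given to leading order by the minimum or the maximum of $J$ between their densities.
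\end{itemize}

\subsection{Physical motivation}

Katz, Lebowitz and Spohn \cite{KLS} introduced the driven lattice gas by applying a constant field to a reversible exclusion process.
The equilibrium measures remain stationary only under an algebraic condition on the rates, the gradient condition.
Otherwise the stationary states are not known, and the Green--Kubo formula for their current comes from a formal expansion in the field \cite{KLS,Spohn}.
The difficulty lies in the order of the limits.
At a fixed field the perturbation is extensive and acts for arbitrarily long times, and one has to exclude that it produces inhomogeneities on very large scales.

For open systems, Krug \cite{Krug} and Popkov and Sch\"utz \cite{PS} proposed the extremal current principle.
Bahadoran \cite{Bah} proved it for attractive systems with product invariant measures.
He pointed out that the boundary remained to be treated for models lacking either property.

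Our starting point is that these questions concern the height function.
It should solve a Hamilton--Jacobi equation, and such an equation is stable under small errors in the flux, however long they act.
We compare the height with smooth barriers through an exponential moment.
The exponent is a large multiple of $\ve$, so the diffusion produces a quadratic gain that absorbs any nonlinearity.
Exponentiating the height goes back to G\"artner \cite{Gar}, and was used beyond simple exclusion in \cite{DT}.
The height is corrected as in Varadhan's non-gradient method \cite{Var,FUY}, in the spirit of perturbed test functions \cite{Evans}.
The errors have to be estimated under the exponentially tilted law.
For this we prove a weighted version of Fritz's local entropy bound \cite{Fritz90}, which is the key step.

\section{Model and main results}

The bond $y$ joins the sites $y$ and $y+1$.
For a configuration $\eta$ of zeros and ones, $\eta^y$ is obtained by exchanging $\eta_y$ and $\eta_{y+1}$, and $\nabla_yf(\eta)=f(\eta^y)-f(\eta)$.
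The shifts are denoted by $\tau_y$ and the Bernoulli measures by $\nu_\rho$.
\begin{itemize}
\item[(h1)] $c$ and $b$ are functions of $(\eta_{1-r},\dots,\eta_r)$ such that $0<c_-\le c\le c_+$, $c(\eta^0)=c(\eta)$ and $b\ge0$.
\end{itemize}
With $c_y=\tau_yc$ and $b_y=\tau_yb$, the generator on $\bZ$ or on the ring $\bZ/N\bZ$ is
\begin{equation}
  \cL=\cL_0+\ve\cL_1,\qquad \cL_0=\sum_yc_y\nabla_y,\qquad \cL_1=\sum_yb_y\nabla_y.
\end{equation}
In these two cases we put $V=0$.

On the segment $\{1,\dots,N-1\}$ we keep the bonds $1\le y\le N-2$, and evaluate their rates with a frozen configuration outside.
To \emph{refresh} a site with density $a$ is to replace its value by an independent Bernoulli variable of mean $a$.
The reservoirs refresh the sites $1$ and $N-1$ at rate $1$, with densities $\alpha$ and $\beta$.
The source refreshes each site $y$ with density $\varrho(y/N)$ at rate $\ve V_y$, where $V_y$ is the integral of $V$ over $|x-y/N|<1/(2N)$.
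The full generator is again called $\cL$.
\begin{itemize}
\item[(h2)] $\alpha,\beta\in(0,1)$, $\varrho\in C([0,1];[0,1])$ and $V\in C((0,1);[0,\infty))$.
Either $V$ is integrable, or $V\to\infty$ at both ends and
\begin{gather*}
  \limsup_{a\to0+}\frac1{a^2}\int_0^a\Big[\frac1{V(x)}+\frac1{V(1-x)}\Big]dx<\infty,\\
  \int_0^{1/2}V(\varrho-\alpha)^2dx+\int_{1/2}^1V(\varrho-\beta)^2dx<\infty.
\end{gather*}
\item[(h3)] $\ve=\ve_N\to0$ and $\ve_NN/\log N\to\infty$.
\end{itemize}
The index $N$ may run through any subsequence.
Hence a quantity that vanishes along all sequences in (h3) also vanishes in the iterated limit $\lim_{\ve\to0}\limsup_{N\to\infty}$.

\subsection{The flux}

For a local function $F$, let
\begin{equation}
  \omega_F=\eta_0-\eta_1+\sum_y\nabla_0\tau_yF,\qquad
  \sigma_F(\rho)=\tfrac12\nu_\rho[c\,\omega_F^2],\qquad \sigma(\rho)=\inf_F\sigma_F(\rho).
\end{equation}
This is the variational form of the Green--Kubo conductivity \cite{Spohn}.
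The infimum is attained at a unique point $\omega_\rho$ in the closure of $\{\omega_F\}$ in $L^2(\nu_\rho)$, and
\begin{equation}\label{eq:pyth}
  \sigma_F(\rho)-\sigma(\rho)=\tfrac12\nu_\rho[c(\omega_F-\omega_\rho)^2].
\end{equation}
The macroscopic flux is
\begin{equation}
  J(\rho)=\nu_\rho[b\,\omega_\rho].
\end{equation}
It is continuous on $[0,1]$, see Section \ref{sec:pre}.

\begin{eg}\label{eg:field}
A constant field $E>0$ turns $c$ into $c\,e^{E(\eta_0-\eta_1)/2}$.
Up to the time change $e^{-E/2}$, this is our model with $\ve=e^E-1$ and $b=c\,\eta_0(1-\eta_1)$.
Since $\omega_\rho$ is odd under the exchange and orthogonal to $\omega_\rho-(\eta_0-\eta_1)$ for the weight $c$,
\[
  J(\rho)=\tfrac12\nu_\rho[c(\eta_0-\eta_1)\omega_\rho]=\sigma(\rho).
\]
This function is smooth by \cite{Ber}.
Already for $c=1+\eta_{-1}\eta_2$ the process is not attractive and the gradient condition fails.
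\end{eg}

\begin{eg}
If $c\equiv1$, then $\cL_0$ is the stirring generator and $J(\rho)=\nu_\rho[b(\eta_0-\eta_1)]$.
Every polynomial vanishing at $0$ and $1$ arises in this way.
In macroscopic time the bulk generator is $N(\sigma_N\cL_0+\cL_1)$ with $\sigma_N=1/\ve$.
\end{eg}

\subsection{Euler limit}

Suppose that $J\in C^1([0,1])$.
A Lax pair $(f,q)$ consists of a convex $f\in C^2$ and a function $q$ with $q'=f'J'$.
For a test function $\phi$, put
\[
  \mathcal P(\phi)=\int f(u_0)\phi(0,\cdot)\,dx+\iint\big[f(u)\partial_t\phi+q(u)\partial_x\phi-f'(u)V(u-\varrho)\phi\big]dxdt.
\]

\begin{defn}\label{defn:ent}
A measurable $u$ with values in $[0,1]$ is an entropy solution of \eqref{eq:bl} if $\mathcal P(\phi)\ge0$ for all Lax pairs and all compactly supported $\phi\ge0$ that vanish near the spatial boundary.
On $(0,1)$ one further condition is imposed.
\begin{itemize}
\item If $V$ is integrable, there is a constant $M$ such that
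\[
  \mathcal P(\phi)+M\int\big[f(\alpha)\phi(t,0)+f(\beta)\phi(t,1)\big]dt\ge0
\]
for all compactly supported $\phi\ge0$ and all Lax pairs with $f(k)=f'(k)=q(k)=0$ for some $k$.
\item If $V$ is not integrable, $\int_0^T\!\int_0^1V(u-\varrho)^2dxdt<\infty$ for all $T$.
\end{itemize}
\end{defn}

The entropy solution is unique.
This is due to \cite{Kru} without boundary, to \cite{Otto,Martin} and \cite[Proposition 2.6]{Xu23} for integrable $V$, and to \cite[Theorem 2.12]{Xu23} for non-integrable $V$.
The second alternative in (h2) is the hypothesis of the last result.

Let $u^N(t,x)=\eta_y(Nt/\ve)$ for $x\in(\frac{y-1}N,\frac yN]$, with the value $0$ if $y$ is not a site.

\begin{thm}[Euler limit]\label{thm:euler}
Assume \textnormal{(h1)--(h3)} and $J\in C^1([0,1])$.
Suppose that $u^N(0,\cdot)\to u_0$ weakly, in probability.
Then, on the line, on the ring and on the segment,
\[
  \sup_{t\le T}\Big|\int\big(u^N(t,x)-u(t,x)\big)\phi(x)\,dx\Big|\longrightarrow0\quad\text{in probability}
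\]
for all $T>0$ and all continuous $\phi$ with compact support, where $u$ is the entropy solution of \eqref{eq:bl}.
\end{thm}

No local equilibrium is required at time $0$.
The singular intensities of order $x^{-\gamma}+(1-x)^{-\gamma}$ that motivate \cite{Xu23}, with the function $\varrho$ given there, satisfy (h2) for every $\gamma>0$.

\subsection{Stationary states}

Here $V=0$, and no regularity of $J$ is assumed.
For a stationary measure $\mu$, let $\cJ(\mu)=\mu[(c_y+\ve b_y)(\eta_y-\eta_{y+1})]$ be the mean current.
Define
\[
  J_*(\alpha,\beta)=\min_{[\alpha,\beta]}J\quad\text{if }\alpha\le\beta,\qquad
  J_*(\alpha,\beta)=\max_{[\beta,\alpha]}J\quad\text{if }\alpha\ge\beta.
\]

\begin{thm}[Stationary currents]\label{thm:current}
Assume \textnormal{(h1)}.
\begin{itemize}
\item[\textnormal{(i)}] On $\bZ$, let $\mathcal I_{\ve,\rho}$ be the set of translation invariant stationary measures under which the asymptotic density equals $\rho$ almost surely.
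Then
\[
  \lim_{\ve\to0}\ \sup_{\rho}\ \sup_{\mu\in\mathcal I_{\ve,\rho}}\big|\ve^{-1}\cJ(\mu)-J(\rho)\big|=0.
\]
\item[\textnormal{(ii)}] On the ring, let $\mu^\ve_{N,m}$ be the stationary measure with $m$ particles.
Then
\[
  \lim_{\ve\to0}\ \limsup_{N\to\infty}\ \max_m\big|\ve^{-1}\cJ(\mu^\ve_{N,m})-J(m/N)\big|=0.
\]
\item[\textnormal{(iii)}] On the segment with $\alpha,\beta\in(0,1)$, let $\mu^\ve_N$ be the stationary measure.
Then
\[
  \lim_{\ve\to0}\ \limsup_{N\to\infty}\big|\ve^{-1}\cJ(\mu^\ve_N)-J_*(\alpha,\beta)\big|=0.
\]
\end{itemize}
\end{thm}

For Example \ref{eg:field}, parts (i) and (ii) are the Green--Kubo formula $\cJ=E\sigma(\rho)+o(E)$, with the thermodynamic limit taken first.

\begin{cor}\label{cor:static}
In the setting of \textnormal{(iii)}, suppose that $J\in C^1([0,1])$ is not constant on any interval.
Suppose also that the extremum $J_*(\alpha,\beta)$ is attained at a single point $\rho_*$.
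Then, under $\mu^\ve_N$ and \textnormal{(h3)}, the density profile converges weakly in probability to the constant $\rho_*$.
\end{cor}

\begin{rem}
At a fixed $\ve>0$ the theorems describe the large system up to an error that vanishes with $\ve$.
They do not give an exact hydrodynamic equation at fixed $\ve$, nor uniqueness of the stationary measure of given density.
The proofs are one-dimensional, and the unperturbed dynamics is assumed reversible for the Bernoulli measures.
At the other end of the range, (h3) is optimal up to the logarithm, since the limit is viscous for $\ve\sim1/N$.
\end{rem}

\subsection{Organization of the paper}

Section \ref{sec:pre} constructs the corrected height.
Section \ref{sec:barrier} proves the comparison with barriers and contains the main argument.
Theorem \ref{thm:euler} is proved in Section \ref{sec:limit}, and the stationary results in Section \ref{sec:stat}.

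\subsection{Notations}

Microscopic time is $s$ and macroscopic time is $t=\ve s/N$.
We extend $J$ to a bounded uniformly continuous function on $\bR$.
If $J\in C^1([0,1])$, the extension is taken $C^1$ with bounded derivative.

Fix a reference bond.
The \emph{height} $H(s,y)$ is determined by
\[
  H(s,y-1)-H(s,y)=\eta_y(s),
\]
and by the rule that $H$ at the reference bond is the net number of particles that have crossed it.
An exchange across $y$ adds $\eta_y-\eta_{y+1}$ to $H(y)$ and changes no other height.
A flip at a site shifts by $\pm1$ the heights separated from the reference bond by that site.
On the ring, $H$ is defined on the periodic lift.
We put $h^N(t,x)=N^{-1}H(Nt/\ve,Nx)$, with linear interpolation, so that $-\partial_xh^N=u^N$.

Let $\nu=\nu_\alpha$ on the segment and $\nu=\nu_{1/2}$ otherwise.
The exchange across the bond $y$ is called \emph{move} $y$.
On the segment, move $0$ is the flip of site $1$ by the reservoir, with rate $c_0=\alpha(1-\eta_1)+(1-\alpha)\eta_1$ and $b_0=0$.
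Each move with its rate $c_y$ is reversible for $\nu$.
For a nonnegative measure $g$ on $\{0,1\}^\La$, with $\La$ finite, and a move $y$ acting inside $\La$, put
\[
  \cD_y(g)=\nu\Big[\big(\nabla_y\sqrt{g/\nu}\,\big)^2\Big].
\]
By convexity, $\cD_y$ decreases when $g$ is replaced by its marginal on a smaller set containing the sites of the move.

\section{Preliminary results}\label{sec:pre}

Let $\chi(\rho)=\rho(1-\rho)$ and $D=\sigma/\chi$.
Comparison with $c\equiv1$ gives $c_-\le D\le c_+$ on $(0,1)$.
Set $D=c_-$ elsewhere, and $A(\rho)=\int_0^\rho D$.

Let $B=\{0,\dots,\ell\}$.
A \emph{sector} is obtained by fixing the configuration outside $B$ and the number $m$ of particles in $B$.
Its uniform measure is written $\langle\cdot\rangle$, and its density is $\rho=m/(\ell+1)$.
Let
\[
  \cL_B=\sum_{y=0}^{\ell-1}c_y\nabla_y,\qquad \cE(f)=-\langle f\cL_Bf\rangle,\qquad
  \|f\|_{-1}^2=\langle f(-\cL_B)^{-1}f\rangle,
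\]
the last for $f$ of mean zero.
We use the following equilibrium result, which is the basis of the non-gradient method.

\begin{thm}[Funaki, Uchiyama and Yau {\cite[Sections 2 and 5]{FUY}}]\label{thm:fuy}
We have $\inf_F\sup_\rho\,[\sigma_F(\rho)-\sigma(\rho)]=0$.
Moreover, uniformly over the sectors,
\[
  \ell^{-1}\|\eta_0-\eta_\ell\|_{-1}^2-\chi(\rho)/D(\rho)\longrightarrow0\quad\text{as }\ell\to\infty.
\]
\end{thm}

By \eqref{eq:pyth}, the polynomial $J_F(\rho)=\nu_\rho[b\,\omega_F]$ satisfies $|J_F-J|\le C(\sigma_F-\sigma)^{1/2}$.
So $\sigma$ and $J$ are continuous on $[0,1]$, and $D$ is continuous on $(0,1)$.

For $F$ depending on the sites in $[-k,k]$, define the \emph{corrected height} and the block density by
\begin{equation}
  U=\frac1\ell\Big[\sum_{y=0}^{\ell-1}H(y)+\sum_{y=k+1}^{\ell-k-1}\tau_yF\Big],\qquad
  \rho_z=\frac1\ell\sum_{y=z}^{z+\ell-1}\eta_y.
\end{equation}
A subscript $z$ on $U$, and on $R$, $R'$ below, denotes the translate by $z$.
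Only the exchanges across $0\le y<\ell$ change $U$, and
\begin{equation}\label{eq:U}
  |\nabla_yU|\le C_F/\ell,\qquad |U_z-U_{z-1}+\rho_z|\le C_F/\ell.
\end{equation}

\begin{lem}\label{lem:corr}
For each $\theta>0$ there is $F$ such that, for all large $\ell$,
\[
  \cL_0U=A(\rho_0)-A(\rho_1)+R,\qquad \cL_1U\le J(\rho_0)+C\theta+R'.
\]
Here $R$ and $R'$ depend on the sites within distance $r$ of $B$ and have mean zero in every sector, $\|R\|_{-1}^2\le\theta^2/\ell$, and $C$ depends only on $b$ and $c$.
\end{lem}

\begin{proof}
Choose $F$ with $\sup(\sigma_F-\sigma)\le\theta^2/2$, and let
\[
  P=\sum_{y\in B}y\,\eta_y+\sum_{y=k+1}^{\ell-k-1}\tau_yF.
\]
Then $\nabla_yU=\ell^{-1}\nabla_yP$ for $0\le y<\ell$.
Also $\nabla_yP=\tau_y\omega_F$, except for a bounded number of bonds $y$ near the ends of $B$.

The sectors $m=0$ and $m=\ell+1$ are trivial.
In the others, let $D_m$ be the average of $D$ over $[\frac{m-1}\ell,\frac m\ell]$.
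Then $A(\rho_0)-A(\rho_1)=\ell^{-1}D_m(\eta_0-\eta_\ell)$, so
\[
  \ell R=\cL_BP-D_m(\eta_0-\eta_\ell),
\]
which has mean zero.
By the equivalence of ensembles, $\|\cL_BP\|_{-1}^2=\cE(P)=\ell\sigma_F(\rho)+O(1)$.
The inner product of $\cL_BP$ and $\eta_0-\eta_\ell$ for the norm $\|\cdot\|_{-1}$ is
\[
  -\langle P(\eta_0-\eta_\ell)\rangle=\ell\,\langle\eta_\ell(1-\eta_0)\rangle=(\ell+1)\chi(\rho).
\]
Indeed, all terms of $P$ other than $\ell\eta_\ell$ are invariant under swapping the sites $0$ and $\ell$.
Theorem \ref{thm:fuy} now gives, uniformly over the sectors,
\[
  \ell\|R\|_{-1}^2=\sigma_F(\rho)-\sigma(\rho)+\frac{\chi(\rho)}{D(\rho)}\big(D_m-D(\rho)\big)^2+o(1).
\]
The middle term tends to zero uniformly, since $D$ is continuous on $(0,1)$ and bounded above and below, and $\chi$ vanishes at the ends.

Finally, take $R'=\cL_1U-\langle\cL_1U\rangle$.
We have $\langle\cL_1U\rangle=J_F(\rho)+O(1/\ell)$, $|J_F-J|\le C\theta$ and $|\rho-\rho_0|\le1/\ell$.
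The second assertion follows from the continuity of $J$.
\end{proof}

\begin{lem}\label{lem:avg}
Let $g$ be a nonnegative measure of mass $Z$ on the configurations of the sites within distance $r$ of $B$, and let $\cD_B=\sum_{y=0}^{\ell-1}\cD_y(g)$.
Then
\[
  g[R]\le C\theta\sqrt{Z\cD_B/\ell}+C_\ell\cD_B,\qquad g[R']\le C_\ell\sqrt{Z\cD_B},
\]
where $C$ depends only on $c$.

On the segment, let $g$ have mass $Z$ and live on a finite set containing $\{1,\dots,n\}$.
Then every function $f$ of these $n$ sites satisfies
\begin{equation}\label{eq:avg-bd}
  g[f]\le\nu[f]\,Z+C_{n,f}\Big(Z\sum_{y=0}^{n-1}\cD_y(g)\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
In a sector, write $\sqrt{g/\nu}=a+w$ with $a$ constant and $\langle w\rangle=0$.
Then
\[
  \langle(a+w)^2R\rangle=2a\langle wR\rangle+\langle w^2R\rangle\le2a\|R\|_{-1}\cE(w)^{1/2}+C_\ell\cE(w),
\]
by the Poincar\'e inequality on a finite connected graph.
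Multiply by the $\nu$-measure of the sector, sum, and use the Cauchy--Schwarz inequality.
This gives the first bound.

For $R'$ we use instead $2a|\langle wR'\rangle|+|\langle w^2R'\rangle|\le C_\ell\langle(a+w)^2\rangle^{1/2}\cE(w)^{1/2}$.
The same argument gives \eqref{eq:avg-bd}, because the moves $0,\dots,n-1$ connect all configurations of $\{1,\dots,n\}$.
\end{proof}

\section{Comparison with barriers}\label{sec:barrier}

Let $W=[x_-,x_+]$ be a compact interval.
On the ring its length is less than $1$.
On the segment $W\subset[0,1)$, and $x_-=0$ is allowed only for integrable $V$.
We call this last situation the \emph{boundary case}.

\begin{defn}
A function $\vf\in C^2([0,T]\times W)$ is a \emph{barrier} if the following hold for some $\delta>0$.
\begin{itemize}
\item[(B1)] $\partial_t\vf\ge J(-\partial_x\vf)+\delta$ everywhere, and $\int_WV<\delta/24$.
\item[(B2)] $\partial_x\vf\ge1$ near $x_+$.
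\item[(B3)] In the boundary case, $-\partial_x\vf(t,0)>\alpha$ for all $t$.
Otherwise $\partial_x\vf\le-2$ near $x_-$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:barrier}
Assume \textnormal{(h1)--(h3)}.
Let $\vf$ be a barrier, and take the reference bond $\lfloor Nx_0\rfloor$ with $x_0\in W$, or the bond $1$ if $x_0=0$ on the segment.
For every $\gamma>0$, all large $N$ and every initial configuration,
\[
  \bP\Big(\sup_{t\le T}\max_W\,[h^N-\vf](t,\cdot)>\max_W\,[h^N-\vf](0,\cdot)+\gamma\Big)\le e^{-\gamma\ve N/4}.
\]
\end{prop}

We extend $\vf$ slightly beyond $W$, and put
\[
  \Phi(s,z)=N\vf(\ve s/N,z/N),\qquad v_z=-\partial_x\vf(\ve s/N,z/N).
\]
Choose $K\ge1$ so that
\begin{equation}\label{eq:K}
  J(\rho)-J(v)\le\frac\delta8+Kc_-(\rho-v)^2\quad\text{for all }\rho,v\in\bR,
\end{equation}
and set $\la=K\ve$.
The remaining parameters are chosen in the order $\theta$, $F$, $\ell$, and then $N\to\infty$.
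In this section, constants denoted by $C$, $C_1$, $C_2$ or $c'$ may depend on $c$, $b$, $\alpha$, $\vf$ and $K$, but not on $\theta$, $F$ or $\ell$.

Let $z_+=\lfloor Nx_+\rfloor$.
Let $z_-=r+1$ in the boundary case and $z_-=\lceil Nx_-\rceil$ otherwise.
For $z_-\le z\le z_+$, define
\begin{equation}
  G_z=\exp\{\la(U_z-\Phi(s,z))\},\qquad Z_z=\bE G_z,\qquad Z=\sum_zZ_z.
\end{equation}
Let $g_z$ be the marginal of the measure $G_z\,d\bP$ on the configuration, at time $s$, of the sites within distance $r$ of $z+B$.
Put
\begin{equation}
  \cD=\frac1\ell\sum_z\sum_{y=z}^{z+\ell-1}\cD_y(g_z).
\end{equation}
In the boundary case $g_{z_-}$ lives on $\{1,\dots,z_-+\ell+r\}$, and for $z=z_-$ we start the inner sum at $y=0$.

\subsection{Entropy of the tilted law}

For the moment, suppose that the initial law charges every configuration of a fixed macroscopic neighbourhood of the window.
The same is then true at all times.

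\begin{lem}\label{lem:entropy}
For all large $N$ there is a function $\cH(s)$ such that
\[
  0\le\cH\le C_2Z,\qquad \frac{d\cH}{ds}+\cD\le C_2\la^2Z.
\]
\end{lem}

\begin{proof}
Let $L=\lceil1/\la\rceil$, so that $L\to\infty$ and $L/N\to0$.
Divide $\{z_-,\dots,z_+\}$ into intervals of length between $L$ and $2L$.
Fix one of them, $I$, with first point $z_I$, and set
\[
  \bar G=\exp\Big\{\la\Big(\frac1{|I|}\sum_{y\in I}H(y)-\Phi(s,z_I)\Big)\Big\},\qquad \bar Z=\bE\bar G.
\]
For $L\le n\le3L$, let $\La_n$ be the set of sites within distance $n$ of $I$, and let $\bar g_n$ be the marginal of $\bar G\,d\bP$ on $\La_n$.
Put
\[
  f_n=\frac{\bar g_n}{\bar Z\nu},\qquad S_n=\bE[\bar G\log f_n],\qquad \cD_{n,y}=\cD_y(\bar g_n).
\]
We use the same notation for the few values of $n$ slightly above $3L$ that occur below.
Since $\nu[f_n]=1$ and $f_n\le C^L$,
\begin{equation}\label{eq:logf}
  0\le S_n\le CL\bar Z,\qquad \nu\big[f_n(1+|\log f_n|)^2\big]\le CL^2.
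\end{equation}

\emph{Step 1: the entropy balance.}
For a transition $\eta\to\eta'$, let $\bar G'$ be the new value of $\bar G$, and let $\psi=f_n(\eta')/f_n(\eta)$.
The normalisation of $f_n$ gives $\bE[\bar G\,\partial_s\log f_n]=0$, so
\begin{equation}\label{eq:balance}
  \frac{dS_n}{ds}=\sum_{\text{transitions}}\bE\big[\text{rate}\cdot\bar G'\log\psi\big]+\bE\big[\log f_n\,(\partial_s+\cL)\bar G\big].
\end{equation}
On $\La_n$ a transition acts trivially, by an exchange, or by a flip.
A change of variables therefore gives
\begin{equation}\label{eq:psi}
  \bE[\bar G\psi]\le C\bar Z.
\end{equation}
Also $\bar G'=(1+O(\la))\bar G$.
The source acts on $\La_n$ at total rate $O(\ve)$.
By \eqref{eq:psi}, it contributes at most $C\la\bar Z$ to the sum in \eqref{eq:balance}.

Call a move \emph{interior} to $\La_n$ if it acts inside $\La_n$ and $c_y$ depends only on the sites of $\La_n$.
For such a move we use $\log\psi\le2(\sqrt\psi-1)$ and $(c_y+\ve b_y)\bar G'=(c_y+O(\la))\bar G$.
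By reversibility and the Cauchy--Schwarz inequality, its contribution is at most
\[
  -\bar Z\,\nu\big[c_y(\nabla_y\sqrt{f_n})^2\big]+C\la\sqrt{\bar Z\cD_{n,y}}\le-2c'\cD_{n,y}+C\la^2\bar Z
\]
for some $c'>0$.

Let $\partial_n$ be the set of the other moves that act on $\La_n$.
These are at most $4r$ exchanges near the ends of $\La_n$.
They leave $\bar G$ unchanged, and they are interior to $\La_{n+2r}$.
The part $\ve b_y$ of the rate contributes at most $C\ve\bar Z$, by \eqref{eq:psi}.
For the part $c_y$, write $g=\bar g_{n+2r}$ and note that $\log\psi$ is odd under the exchange.
Hence
\begin{align*}
  g[c_y\log\psi]&=\sum_{\xi:\,\psi(\xi)>1}c_y(\xi)\big(g(\xi)-g(\xi^y)\big)\log\psi(\xi)\\
  &\le C\sum_\xi\sqrt g\,\big|\nabla_y\sqrt g\big|\log^+\psi
  \le C\sqrt{\bar Z\cD_{n+2r,y}}.
\end{align*}
The last step uses $(\log^+\psi)^2\le C\psi$ and \eqref{eq:psi}.

It remains to bound the last term of \eqref{eq:balance}.
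With $j_y=c_y(\eta_y-\eta_{y+1})$,
\[
  (\partial_s+\cL)\bar G=\bar G\Big[\frac\la{|I|}\sum_{y\in I}j_y+O(\la^2)\Big].
\]
By \eqref{eq:logf}, the remainder contributes at most $C\la\bar Z$.
Every $y\in I$ is interior, and $j_y$ is odd under the exchange.
For $a\ge a'>0$ we have
\[
  |a\log a-a'\log a'|\le2\sqrt a\,\big(\sqrt a-\sqrt{a'}\big)(1+|\log a|).
\]
Together with \eqref{eq:logf}, this yields
\[
  \bE[\bar Gj_y\log f_n]=-\tfrac12\bar Z\,\nu\big[j_y\nabla_y(f_n\log f_n)\big]\le CL\sqrt{\bar Z\cD_{n,y}}.
\]
After multiplication by $\la/|I|$, this is at most $c'\cD_{n,y}+C\la^2\bar Z$.
There are $O(1/\la)$ interior moves, so altogether
\begin{equation}\label{eq:Sn}
  \frac{dS_n}{ds}\le-c'\sum_{y\text{ interior}}\cD_{n,y}+C\la\bar Z+C\sum_{y\in\partial_n}\sqrt{\bar Z\cD_{n+2r,y}}.
\end{equation}

\emph{Step 2: averaging over the size of the box.}
Put $w_n=(3L-n)/L^2$ and $\bar S=\sum_{n=L}^{3L}w_nS_n$.
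Let $\Delta_y$ be the sum of $w_n\cD_{n,y}$ over those $n\in[L,3L]$ for which $y$ is interior to $\La_n$.
Recall that $\cD_{n,y}$ increases with $n$.
If $y\in\partial_n$ and $n\le3L-4r$, then
\[
  \Delta_y\ge\cD_{n+2r,y}\sum_{n'=n+2r}^{3L}w_{n'}\ge\tfrac18L^2w_n^2\,\cD_{n+2r,y}.
\]
So $w_n\sqrt{\bar Z\cD_{n+2r,y}}\le a\Delta_y+2\bar Z/(aL^2)$ for every $a>0$.
Each $y$ belongs to at most $2r$ of the sets $\partial_n$.
For the last $4r$ values of $n$ we simply use $w_n\le4r/L^2$ and $\cD_{n+2r,y}\le C\bar Z$.

Multiply \eqref{eq:Sn} by $w_n$, sum over $n$, and take $a$ small.
Since $\sum_nw_n\ge2$, we obtain
\begin{equation}\label{eq:Sbar}
  \frac{d\bar S}{ds}+c'\sum_{y\text{ interior to }\La_L}\cD_{L,y}\le C\la\bar Z,\qquad 0\le\bar S\le CL\bar Z.
\end{equation}

\emph{Step 3: change of weight.}
Let $z\in I$ and $N$ be large.
The ratio $\pi_z=G_z/\bar G$ involves only differences of heights and the translates of $F$ in $U_z$.
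It is therefore a function of $s$ and of the configuration in $\La_L$.
It lies between $1/C$ and $C$.
By \eqref{eq:U}, a move changes $\log\pi_z$ by at most $2\la$ once $\ell\ge C_F$.
Since $g_z$ is a marginal of $\pi_z\bar g_L$,
\[
  \cD_y(g_z)\le\cD_y(\pi_z\bar g_L)\le C\cD_{L,y}+C\la^2\bar Z.
\]
In the definition of $\cD$, each move $y$ occurs for at most $\ell+1$ values of $z$.
So the terms with $z\in I$ contribute at most $C\sum_y\cD_{L,y}+C\la^2L\bar Z$, where $y$ runs over the moves interior to $\La_L$.

Finally, $L\bar Z$ is comparable to $\sum_{z\in I}Z_z$.
By \eqref{eq:Sbar}, the lemma holds with $\cH$ equal to a constant multiple of $\sum_I\bar S$.
\end{proof}

\subsection{The exponential moment}

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
We first compute the drift of $G_z$.
By \eqref{eq:U}, the exchanges contribute
\[
  G_z\big[\la\cL_0U_z+\la\ve\cL_1U_z+O(C_F\la^2/\ell)\big].
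\]
The reservoirs do not change $U_z$.
The source changes it by at most $2$, at total rate at most $\ve\delta/24$, and so contributes at most $\la\ve G_z\delta/8$.
By Lemma \ref{lem:corr} and (B1),
\begin{equation}\label{eq:drift}
\begin{aligned}
  (\partial_s+\cL)G_z\le{}&\la G_z\big[A(\rho_z)-A(\rho_{z+1})+R_z+\ve R'_z\big]\\
  &+\la\ve G_z\Big[J(\rho_z)-J(v_z)-\frac{7\delta}8+C\theta+\frac{KC_F}\ell\Big].
\end{aligned}
\end{equation}

Put $a_z=A(\rho_z)-A(v_z)$.
Then $A(\rho_z)-A(\rho_{z+1})=a_z-a_{z+1}+O(1/N)$, and $1/N=o(\ve)$.
By \eqref{eq:U},
\[
  G_z-G_{z-1}=-\la G_z\big[\rho_z-v_z+O(C_F/\ell)+o(1)\big].
\]
Also $a_z(\rho_z-v_z)\ge c_-(\rho_z-v_z)^2$.
Summation by parts gives
\begin{equation}\label{eq:gain}
\begin{aligned}
  \sum_zG_z\big[A(\rho_z)-A(\rho_{z+1})\big]\le{}&\ve\sum_zG_z\Big[-Kc_-(\rho_z-v_z)^2+\frac{KC_F}\ell+o(1)\Big]\\
  &+G_{z_-}(a_{z_-}+C\la)+CG_{z_+}.
\end{aligned}
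\end{equation}
By \eqref{eq:K}, the quadratic term absorbs $J(\rho_z)-J(v_z)$ up to $\delta/8$.
Take $\theta$ small and then $\ell$ large.
For large $N$, \eqref{eq:drift} and \eqref{eq:gain} yield
\begin{equation}\label{eq:Z1}
\begin{aligned}
  \frac{dZ}{ds}\le{}&-\frac\delta2\la\ve Z+\la\sum_z\big(g_z[R_z]+\ve g_z[R'_z]\big)\\
  &+\la\bE\big[G_{z_-}(a_{z_-}+C\la)\big]+C\la Z_{z_+}.
\end{aligned}
\end{equation}

Consider the two end terms.
The slope of $H$ lies in $[-1,0]$.
By (B2), $G_{z_+}\le Ce^{-c'\la N}\sum_zG_z$, so the last term is $o(\la^2)Z$ by (h3).
Outside the boundary case, (B3) gives the same bound at $z_-$.

In the boundary case, $\nu_\alpha[A(\rho_{z_-})]\to A(\alpha)$ as $\ell\to\infty$, while $v_{z_-}$ stays above $\alpha$ by a fixed amount.
Thus $\nu[a_{z_-}]+C\la\le-c'$ for large $\ell$ and $N$.
By \eqref{eq:avg-bd}, the term at $z_-$ is at most
\[
  \la\Big(-c'Z_{z_-}+C_\ell\sqrt{Z_{z_-}\cD}\Big)\le C_\ell\la\cD=o(1)\cD.
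\]

By Lemma \ref{lem:avg} and the Cauchy--Schwarz inequality, the second term of \eqref{eq:Z1} is at most
\[
  C\theta\la\sqrt{Z\cD}+C_\ell\la\cD+C_\ell\la\ve\sqrt{Z\cD}.
\]
Hence, for large $N$,
\[
  \frac{dZ}{ds}\le-\frac\delta2\la\ve Z+C_1\theta(\la^2Z+\cD).
\]
Adding $C_1\theta$ times the inequality of Lemma \ref{lem:entropy}, we get
\[
  \frac d{ds}\big(Z+C_1\theta\cH\big)\le\Big[-\frac\delta2+C_1(1+C_2)K\theta\Big]\la\ve Z.
\]
The constants $C_1$, $C_2$ and $K$ do not depend on $\theta$.
We can therefore fix $\theta$ so that the bracket is negative and $C_1C_2\theta\le1$.
It follows that
\begin{equation}\label{eq:Z2}
  Z(s)\le2Z(0),\qquad 0\le s\le TN/\ve.
\end{equation}
This inequality is linear in the initial law, so it extends by continuity to every initial law.

Start from a given configuration, and add a constant to $\vf$ so that $\max_W[h^N-\vf](0,\cdot)=0$.
Since $U_z-H(z)$ is bounded, $Z(0)\le CN$.
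By \eqref{eq:Z2} and Markov's inequality,
\[
  \bP\Big(\max_z\,[H(s,z)-\Phi(s,z)]\ge\gamma N/2\Big)\le CNe^{-\gamma\ve N/2}.
\]
We sum this over the $O(N^2)$ integer times $s\le TN/\ve$.
In one unit of time, the change of each $H(\cdot,z)$ is dominated by a Poisson variable of bounded mean.
It exceeds $\gamma N/4$ with probability at most $e^{-N}$.
By (h3), the polynomial factors are absorbed in the exponent.
\end{proof}

The class of models is invariant under the exchange of particles and holes, and under the reflection of space.
The first sends $J(\rho)$ to $-J(1-\rho)$, and the second sends $J$ to $-J$.
Both reverse the sign of the height, up to a linear function.
Proposition \ref{prop:barrier} thus also gives the corresponding lower bounds, and both bounds at the right end of the segment.

\section{Identification of the limit}\label{sec:limit}

From now on $h^N$ is the height with reference bond $\lfloor N/2\rfloor$.
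We write $h^{N,x_0}$ for the height with reference point $x_0$, as in Proposition \ref{prop:barrier}.
In this section the initial laws are arbitrary.

For a continuous $h$ with $u=-\partial_xh\in[0,1]$, let
\begin{equation}
  \Gamma(t,x)=\int_{1/2}^xV(\varrho-u(t,\cdot))\,dx'.
\end{equation}
This function is continuous, up to the boundary if $V$ is integrable.
Consider the problem
\begin{equation}\label{eq:hj}
  \partial_th=J(-\partial_xh)-\Gamma,\qquad -\partial_xh(t,0)=\alpha,\quad -\partial_xh(t,1)=\beta,
\end{equation}
in the viscosity sense \cite{CL,Lions}.
Thus $h$ is a subsolution if, for smooth $\phi$, the inequality $\partial_t\phi\le J(-\partial_x\phi)-\Gamma$ holds at every local maximum of $h-\phi$ with $t>0$.
The points with $x=0$ and $-\partial_x\phi\le\alpha$ are exempted, and so are those with $x=1$ and $-\partial_x\phi\ge\beta$.
For supersolutions, maxima become minima and the three inequalities are reversed.

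\begin{prop}\label{prop:visc}
The sequence $h^N$ is tight for locally uniform convergence.
Every limit point is almost surely continuous and solves the equation in \eqref{eq:hj} in the interior.
On the segment with integrable $V$, it also satisfies the boundary conditions.
\end{prop}

\begin{proof}
Let $x_0$ be an interior point, $W=[x_0-\kappa,x_0+\kappa]$ and $M=\sup|J|+1$.
Take $\vf=Mt+\psi(x)$, with $|\psi'|\le2$ and $\psi'=\pm2$ near $x_0\pm\kappa$.
For small $\kappa$ this is a barrier.
Apply Proposition \ref{prop:barrier} from a time $t_1$ on, together with its symmetric version.
With probability at least $1-2e^{-\kappa\ve N/4}$,
\begin{equation}\label{eq:lip}
  |h^{N,x_0}(t,x_0)-h^{N,x_0}(t_1,x_0)|\le M(t-t_1)+4\kappa,\qquad t_1\le t\le T.
\end{equation}

The increment in time of $h^{N,x_0}-h^N$ is $N^{-1}$ times the net number of particles created by the source between the two reference bonds, with the sign of $x_0-\frac12$.
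It is the sum of a compensator that is uniformly Lipschitz in $t$ and a martingale of variance $O(1/N)$.
As $h^N$ is $1$-Lipschitz in $x$, tightness and the continuity of the limits follow.
Along a subsequence with limit $h$, the height $h^{N,x_0}$ converges to
\[
  h^{x_0}(t,x)=h(t,x)+\int_0^t\Gamma(t',x_0)\,dt',
\]
up to an additive constant.
For integrable $V$ this includes $x_0=0$.

For each barrier and each starting time, Proposition \ref{prop:barrier} shows that almost surely $\max_W(h^{x_0}-\vf)$ never exceeds its starting value.
We may assume that this holds simultaneously for a countable family of barriers.

Suppose that $h-\phi$ has a local maximum at $(t_0,x_0)$ where the subsolution inequality fails.
Here either $x_0$ is interior, or $x_0=0$ and $v>\alpha$, with $v=-\partial_x\phi(t_0,x_0)$.
Write $\partial_t\phi+\Gamma=J(v)+4\delta$ at this point, so that $\delta>0$.
Let $\vartheta$ be smooth and convex, with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta'=|v|+3$ on $[2,\infty)$.
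Choose $M'>0$ such that $J(v\pm p)\le J(v)+\delta+M'p$ for all $p\ge0$.
For $t_0-\kappa\le t\le t_0$, define
\[
  \vf=(J(v)+2\delta)(t-t_0)-v(x-x_0)+\kappa\,\vartheta\Big(\frac{|x-x_0|+M'(t-t_0)}\kappa\Big).
\]
For small $\kappa$, this is a barrier on the part $W$ of the domain where $|x-x_0|\le(M'+3)\kappa$.

Normalise $h^{x_0}(t_0,x_0)=0$.
Since $\vartheta\ge0$, the maximum property gives
\[
  \max_W\,(h^{x_0}-\vf)(t_0-\kappa,\cdot)\le-2\delta\kappa+o(\kappa)<0=(h^{x_0}-\vf)(t_0,x_0).
\]
This strict inequality persists when the parameters of $\vf$ are slightly changed, keeping $x_0=0$ in the boundary case.
So we may take $\vf$ from a countable family fixed in advance, and we reach a contradiction.
The other inequalities follow by symmetry.
\end{proof}

The next lemma is the classical link between viscosity and entropy solutions.
We recall the argument because the source is only integrable.

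\begin{lem}\label{lem:equiv}
Let $J\in C^1$, let $h$ be as in Proposition \ref{prop:visc}, and let $u=-\partial_xh$.
Then $u$ is an entropy solution of \eqref{eq:bl} with initial datum $u(0,\cdot)$.
\end{lem}

\begin{proof}
First consider the segment with integrable $V$.
We regard $g=V(\varrho-u)$ as a given function in $L^1((0,T)\times(0,1))$.
Choose smooth, compactly supported $g_n\to g$ in $L^1$.
Choose smooth initial data compatible with $\alpha$ and $\beta$ that converge to $u(0,\cdot)$ in $L^1$.

Solve $\partial_tw+\partial_xJ(w)=\kappa\partial_x^2w+g_n$ with these data and the Dirichlet values $\alpha$, $\beta$.
A suitable primitive of $-w$ solves the viscous version of \eqref{eq:hj}, with $\Gamma_n=\int_{1/2}^xg_n$ in place of $\Gamma$.
As $\kappa\to0$, $w$ converges to the entropy solution $u_n$ with source $g_n$ \cite{BLN,Otto,Martin}.
The primitive converges to the viscosity solution $h_n$ \cite{Lions}.
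Hence $u_n=-\partial_xh_n$.

The comparison principle for the Neumann problem gives
\[
  \|h_n-h\|_\infty\le\|h_n(0,\cdot)-h(0,\cdot)\|_\infty+\int_0^T\|\Gamma_n(t,\cdot)-\Gamma(t,\cdot)\|_\infty\,dt\longrightarrow0.
\]
By $L^1$-contraction, $u_n$ is a Cauchy sequence in $C([0,T];L^1)$.
So $u_n\to u$ strongly.
The entropy inequalities pass to the limit, since $u$ is bounded and it is enough to use Lipschitz entropies.

In the other cases, run the same construction on a compact interior interval, with arbitrary boundary values, starting from $h(t_1,\cdot)$ at any time $t_1$.
By the finite speed of propagation for viscosity solutions \cite{CL}, the result agrees with $h$ in the triangle of determinacy.
A partition of unity gives $\mathcal P(\phi)\ge0$ for all $\phi\ge0$ that vanish near the spatial boundary.

It remains to check the energy bound when $V$ is not integrable.
Take $f(u)=\frac12(u-\alpha)^2$.
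Take $\phi$ to be the product of a fixed cutoff in time and a function of $x$ that rises from $0$ to $1$ on $(1/n,2/n)$ and falls back to $0$ on $(1/2,3/4)$.
Its derivatives are bounded in $L^1$ uniformly in $n$, so
\[
  \iint V(u-\alpha)(u-\varrho)\phi\,dxdt\le C.
\]
Now $2(u-\alpha)(u-\varrho)\ge(u-\varrho)^2-(\varrho-\alpha)^2$.
Letting $n\to\infty$ and using (h2) gives the bound on $(0,1/2)$.
The other half is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
By Proposition \ref{prop:visc} and Lemma \ref{lem:equiv}, every limit point of $h^N$ is almost surely such that $-\partial_xh$ is an entropy solution with datum $u_0$.
The entropy solution is unique.
Locally uniform convergence of the heights gives the weak convergence of $u^N(t,\cdot)$, uniformly in $t\le T$.
\end{proof}

\section{Stationary states}\label{sec:stat}

\begin{proof}[Proof of Theorem \ref{thm:current}]
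It is enough to argue along sequences that satisfy (h3).
In (i) and (ii) we may assume that the densities converge to some $\rho$.
In (i), $N$ is only a scaling parameter.
Given $\ve\to0$ and the measures $\mu$, we choose $N$ so large that (h3) holds and $h^N(0,x)\to-\rho(x-\frac12)$ locally uniformly, in probability.

Start the process from the stationary measure.
Then
\begin{equation}\label{eq:mean}
  \bE\,h^N(T,\tfrac12)=T\ve^{-1}\cJ+O(1/N).
\end{equation}
By \eqref{eq:lip}, $|h^N(T,\frac12)|$ is bounded by a constant outside an event of probability $2e^{-\kappa\ve N/4}$.
Its second moment is $O(\ve^{-2})=O(N^2)$, by counting jumps.
By (h3) it is uniformly integrable.

Let $h$ be a limit point.
Since $V=0$, it is a Lipschitz viscosity solution of $\partial_th=J(-\partial_xh)$.
In (i) and (ii), the function $J(\rho)t-\rho(x-\frac12)$ is another solution, and the two differ by at most $1$ at time $0$.
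By the comparison principle,
\[
  |h(T,\tfrac12)-TJ(\rho)|\le1.
\]

In (iii), let $\rho_*$ be a point where the extremum $J_*=J_*(\alpha,\beta)$ is attained.
We claim that $J_*t-\rho_*(x-\frac12)$ solves \eqref{eq:hj}, boundary conditions included.
At $x=0$, the subsolution property requires $J_*\le J(v)$ for $\alpha<v\le\rho_*$.
The supersolution property requires $J_*\ge J(v)$ for $\rho_*\le v<\alpha$.
At $x=1$, the two requirements are $J_*\le J(v)$ for $\rho_*\le v<\beta$, and $J_*\ge J(v)$ for $\beta<v\le\rho_*$.
All four follow from the definition of $J_*$.
The comparison principle for the Neumann problem gives $|h(T,\frac12)-TJ_*|\le1$.

In each case, \eqref{eq:mean} shows that every limit of $\ve^{-1}\cJ$ lies within $1/T$ of the asserted value.
Since $T$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:static}]
Start from $\mu^\ve_N$.
By Proposition \ref{prop:visc} and Lemma \ref{lem:equiv}, every limit point $u$ is a random entropy solution.
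The law of $u(t,\cdot)$ does not depend on $t$.
By the comparison principle, $u$ lies between the entropy solutions with initial data $0$ and $1$.
Under our hypotheses, both converge to $\rho_*$ in $L^1$ as $t\to\infty$, by the asymptotic stability theorem in \cite[Section 2.2]{Bah}.
Hence $u(0,\cdot)=\rho_*$ almost surely.
\end{proof}

\end{document}
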